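\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}
\title[Quasisimilarity and minimal invariant subspaces]{Quasisimilarity and the complexity of minimal invariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hilbert space operator is called \emph{transitive} if it has no nontrivial closed invariant subspace. Such operators are now known to exist, and this article concerns the problem of recognizing them. We construct a transitive operator that is quasisimilar to an operator with a nontrivial invariant subspace, which answers a classical question. We also prove that the transitive operators form a complete coanalytic set, so that no Borel condition characterizes the existence of invariant subspaces. The same is true of the generators of minimal invariant subspaces of any operator with a universal translate. For the composition operator on $H^2(\D)$ with symbol $\phi_a(z)=az+(1-a)$, minimality has no Borel characterization even among bounded functions that vanish to high order at $1$.
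\end{abstract}
\maketitle

\section{Introduction}
Let $\HH$ be a separable infinite dimensional complex Hilbert space. A bounded operator on $\HH$ is \emph{transitive} if its only closed invariant subspaces are $\{0\}$ and $\HH$. The \emph{Invariant Subspace Problem} (ISP) was settled in December 2026, when Claude (Anthropic) \cite{Claude} constructed a transitive operator. Accounts of the construction are given in \cite{CCFH} and \cite{MG}. It followed OpenAI's example \cite{OpenAI} of an operator without nontrivial hyperinvariant subspaces. Since some operators have invariant subspaces and others do not, the problem is now to tell the two kinds apart. One classical way to find invariant subspaces is to compare the operator with a better understood one.

\medskip\noindent\textbf{Definition.} \emph{Two Hilbert space operators $T$ and $S$ are quasisimilar if there are bounded injective operators $X$ and $Y$ with dense ranges such that $XT=SX$ and $TY=YS$.}

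\medskip
This relation is due to Sz.-Nagy and Foia\c{s} \cite{SNF}. It preserves the existence of nontrivial \emph{hyperinvariant} subspaces (see \cite{Hoover}), although not the lattice that they form \cite{Herrero}. Whether it preserves the existence of nontrivial \emph{invariant} subspaces is a long-standing question (see \cite{Kubrusly} and \cite{RR}), which to our knowledge has remained open.

A second way goes through function theory. An operator $U$ is \emph{universal} in the sense of Rota \cite{Rota} if every operator on $\HH$ has a non-zero multiple that is similar to the restriction of $U$ to an invariant subspace. For a vector $f$ write
\[
K_f=\overline{\operatorname{span}}\{U^nf:n\geq0\}.
\]
A non-zero invariant subspace is \emph{minimal} if it contains no smaller one, and every minimal subspace has the form $K_f$. Nordgren, Rosenthal and Wintrobe \cite{NRW} proved that the composition operator $C_\phi f=f\circ\phi$ on $H^2=H^2(\D)$ has universal translates when $\phi$ is a hyperbolic automorphism of $\D$. Carmo and Noor \cite{CN} determined all linear fractional symbols with this property and found among them
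\[
\phi_a(z)=az+(1-a),\qquad 0<a<1.
\]
These results led to a program of deciding the minimality of $K_f$ from the behaviour of $f$ near the fixed points of the symbol (see \cite{CEN1}, \cite{CN}, \cite{GG}, \cite{Matache}). Recently Carmo, Eidt and Noor \cite{CEN2} showed that a transitive operator produces infinite dimensional minimal subspaces of $C_{\phi_a}$ whose elements vanish radially at $1$. They left open whether an infinite dimensional minimal subspace can contain a non-zero function in $H^p$ for some $p>2$.

The article is organized as follows. Section 2 collects the background. In Section 3 we construct a family of operators $T_\omega$ indexed by countable trees, and in Section 4 we show that they are all quasisimilar. In Section 5 we prove that $T_\omega$ has a nontrivial invariant subspace exactly when the tree has an infinite branch (see Theorem \ref{main}). This answers the question on quasisimilarity.

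\begin{thm}\label{A}
There are quasisimilar quasinilpotent operators $T$ and $S$ on $\HH$ such that $S$ has a nontrivial invariant subspace and $T$ has none.
\end{thm}

It also determines the complexity of transitivity. We give the unit ball of $\mathcal B(\HH)$ the strong operator topology, in which it is a Polish space.

\begin{thm}\label{B}
The transitive contractions form a complete coanalytic subset of the unit ball of $\mathcal B(\HH)$. In particular this set is not Borel.
\end{thm}

Hence no condition built from the matrix entries of $T$ by countably many limits and countable quantifiers is equivalent to the existence of a nontrivial invariant subspace. Section 6 applies this to universal operators.

\begin{thm}\label{C}
If $U-\lambda I$ is universal for some $\lambda\in\C$, then the set of vectors $f$ for which $K_f$ is a minimal invariant subspace of $U$ is complete coanalytic.
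\end{thm}

For $C_{\phi_a}$ the difficulty is already present among very regular functions. The next result also answers the question from \cite{CEN2}, with $p=\infty$.

\begin{thm}\label{D}
Let $0<a<1$ and $m>0$. There is a compact set $\mathcal F\subset H^2$ with the following properties.
\begin{enumerate}
\item Each $f\in\mathcal F$ extends holomorphically to $\C\setminus[1,\infty)$ and satisfies $|f(z)|\leq C|1-z|^m$ on $\D$, with $C$ independent of $f$.
\item The spaces $K_f$ for $f\in\mathcal F$ are infinite dimensional, and the restrictions of $C_{\phi_a}$ to them are mutually quasisimilar.
\item The set of $f\in\mathcal F$ for which $K_f$ is minimal is complete coanalytic.
\end{enumerate}
\end{thm}

The operators $T_\omega$ are completions, in different norms, of a single tower of nilpotent matrices. The coupling of the matrices (Lemma \ref{coupling}), the polynomials \eqref{split} and the averaging argument in Proposition \ref{transitive family} come from \cite{Claude}, as presented in \cite{CCFH} and \cite{MG}. We include their proofs. What is new is the family of norms, and the resulting gap between the commutant of $T_\omega$ and the strong closure of its polynomials. When there is no branch we bridge this gap by a transfinite iteration of limits. That idea is modelled on Sarason's work on weak-star generators \cite{Sarason} and on the theory of sets of uniqueness \cite{KL}. Along a branch we build an invariant subspace by successive corrections, in the spirit of Brown \cite{Brown}.

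\section{Preliminaries}
\subsection{Transitive families}
Subspaces are closed and $\N=\{0,1,2,\ldots\}$. A family $\GG$ of operators is \emph{transitive} if its members have no common nontrivial invariant subspace. This holds if for all non-zero $\xi,\eta$ there is $G\in\GG$ with $\ip{G\xi}{\eta}\neq0$. We write $\WW(T)$ for the strong closure of the polynomials in $T$. Every invariant subspace of $T$ is invariant under $\WW(T)$. So $T$ is transitive if $\WW(T)$ contains a transitive family.

\subsection{Coanalytic sets and trees}
A subset of a Polish space is \emph{coanalytic} if its complement is the projection of a Borel subset of a product with another Polish space. A coanalytic set is \emph{complete} if every coanalytic subset of a zero-dimensional Polish space is its preimage under a continuous map. Such a set is not Borel. A coanalytic set that has a complete continuous preimage is itself complete. The basic example is the set of trees of finite sequences of natural numbers that have no infinite branch \cite[Theorem 27.1]{Kechris}.

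We code trees by their parent functions. Consider the compact space
\[
\Omega=\prod_{n\in\N}\{-1,0,\ldots,n-1\}.
\]
Given $\omega\in\Omega$, we call $n$ a \emph{child} of $\omega(n)$. This makes $\N\cup\{-1\}$ a tree with root $-1$. A \emph{branch} of $\omega$ is a sequence $n_0<n_1<\cdots$ in $\N$ with $\omega(n_{k+1})=n_k$ for all $k$. Let $\WF$ be the set of $\omega\in\Omega$ that have no branch.

\begin{prop}\label{WF}
The set $\WF$ is complete coanalytic.
\end{prop}
\begin{proof}
Its complement is the projection of a closed subset of $\Omega\times\N^\N$. List the finite sequences of natural numbers as $\sigma_0,\sigma_1,\ldots$, each after its proper initial segments. Given a tree $\mathcal S$ of finite sequences, define $\omega$ as follows. If $\sigma_n$ is non-empty and lies in $\mathcal S$, let $\omega(n)$ be the index of the sequence obtained by deleting its last term. Otherwise let $\omega(n)=-1$. The map $\mathcal S\mapsto\omega$ is continuous, and $\omega$ has a branch exactly when $\mathcal S$ has an infinite branch.
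\end{proof}

\subsection{A model for $C_{\phi_a}$}
We use a variant of the Paley--Wiener model in \cite{CN}. The Laguerre polynomials $L_n$ form an orthonormal basis of $L^2(\R_+,e^{-u}du)$, and $\sum_n L_n(u)z^n=(1-z)^{-1}e^{-uz/(1-z)}$. Hence $\mathcal Lg=\sum_n\ip{g}{L_n}z^n$ defines a unitary operator of $L^2(\R_+,e^{-u}du)$ onto $H^2$, and
\begin{equation}\label{Laguerre}
(\mathcal Lg)(z)=\int_0^\infty g((1-z)u)e^{-u}\,du,\qquad -1<z<1.
\end{equation}
Since $1-\phi_a(z)=a(1-z)$, the operator $\mathcal L^{-1}C_{\phi_a}\mathcal L$ is the dilation $g(u)\mapsto g(au)$.

\subsection{Coupling nilpotent matrices}
Let $t$ be a nilpotent operator with a cyclic vector on a complex vector space $E$ of dimension $q\geq1$. Its invariant subspaces are $\ran t^k=\ker t^{q-k}$ for $0\leq k\leq q$, and its cyclic vectors are those outside $\ran t$.

We write vectors in $E^{d+1}$ as $v=(v_0,\ldots,v_d)$ and call the coordinates \emph{slots}. Let $[b]_j$ be the vector with $b$ in slot $j$ and zeros elsewhere, and put
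\[
Vb=\frac{[b]_0+[b]_d}{\sqrt2}.
\]
For operators $A,B$ on $E$, the operator $A\otimes1$ acts as $A$ in every slot. The operator $A\oplus0\oplus B$ acts as $A$ in slot $0$, as $B$ in slot $d$, and as zero in the others.

\begin{lem}[\cite{Claude}; see \cite{CCFH}, \cite{MG}]\label{coupling}
Let $e$ be a cyclic vector for $t$ and let $\tau>0$. There are an integer $d\geq2q$, numbers $u_0,\ldots,u_d$ with $u_0=-1$, $u_d=1$ and $|u_j|\leq\tau$ for $0<j<d$, and an operator $r$ on $E^{d+1}$ with the following properties. For $\varepsilon>0$ define
\[
x=t\otimes1,\qquad (yv)_j=u_jtv_j+\tau v_{j-1}\quad(v_{-1}=0),\qquad s=x+\varepsilon r.
\]
\begin{enumerate}
\item[(a)] The operators $x$ and $y$ commute. For $0\leq i<q$ and $0\leq j\leq d$, the vector $x^iy^j[e]_0$ equals $\tau^jt^ie$ in slot $j$ and vanishes in the later slots. These vectors form a basis of $E^{d+1}$.
\item[(b)] We have $s^q=\varepsilon y$. The operator $s$ is nilpotent and $Ve$ is cyclic for it.
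\item[(c)] If $v_0\neq0$, then $s^2\C[s]v$ contains $[b]_d$ for every $b\in E$.
\end{enumerate}
\end{lem}
\begin{proof}
Begin with the list $-1,1$. For $k=1,\ldots,q-1$ in turn, let $c$ be the sum of the $k$-th powers of the current list. Append $M$ copies of each $k$-th root of $-c/(kM)$, where $M$ is so large that these roots have modulus at most $\tau$. This makes the $k$-th power sum zero and leaves the lower ones unchanged. Append zeros until $d\geq 2q$, and place $-1$ and $1$ at the ends. Taking logarithms gives
\begin{equation}\label{multipliers}
\prod_{j=0}^d(1-u_jz)\equiv1\pmod{z^q}.
\end{equation}

Part (a) is immediate from the triangular form of $y$. The operator $y-u_jx$ sends vectors that vanish before slot $j$ to vectors that vanish before slot $j+1$. So $\prod_j(y-u_jx)=0$. By \eqref{multipliers} and $x^q=0$ this product equals $y^{d+1}$.

Put $g_{i,j}=x^iy^j[e]_0$, so that $g_{i,d+1}=0$. Define $rg_{q-1,j}=g_{0,j+1}$, and $rg_{i,j}=0$ for $i<q-1$. Then $sg_{i,j}=g_{i+1,j}$ for $i<q-1$ and $sg_{q-1,j}=\varepsilon g_{0,j+1}$. Hence $s$ is nilpotent and cyclic, and $s^q=\varepsilon y$. The range of $s$ is spanned by the $g_{i,j}$ with $(i,j)\neq(0,0)$, and slot $0$ of each of these lies in $\ran t$. So $Ve\notin\ran s$, which proves (b).

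Every vector in the range of $y^q$ vanishes in slot $0$, and $y^q[b]_d=0$. As $s^{q^2}=\varepsilon^qy^q$, it follows that if $v_0\neq0$ then $\C[s]v=\ran s^k$ with $k<q^2$. Since $d\geq2q$,
\[
s^2\C[s]v\supset\ran s^{q^2+1}\supset\ran s^{q(d+1)-q^2}=\ker s^{q^2}\ni[b]_d.\qedhere
\]
\end{proof}

\section{The operators $T_\omega$}
We start with $E_0=\C$, $t_0=0$ and $e=1$. At step $n$ we apply Lemma \ref{coupling} to $t_n$ and put
\[
E_{n+1}=E_n^{d+1},\qquad t_{n+1}=s.
\]
We identify $E_n$ with the subspace $VE_n$ of $E_{n+1}$, so that $e$ is cyclic for every $t_n$. Let $q_n=\dim E_n$. The parameters $\tau$ and $\varepsilon$ of step $n$, and a further number $R_n\geq1$, will be chosen in Lemma \ref{parameters}. None of them depends on $\omega$.

We first define Hilbert norms $|\cdot|_m$ for $m\geq-1$ and $\norm{\cdot}_\omega$ for $\omega\in\Omega$. On $E_0$ each of them is the modulus. For $v\in E_{n+1}$ let
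\begin{gather*}
|v|_m^2=\sum_{j=0}^d|v_j|_m^2\quad(m\neq n),\qquad\qquad |v|_n^2=\sum_{j=0}^dR_n^{2j}|v_j|_n^2,\\
\norm{v}_\omega^2=\norm{v_0}_\omega^2+\sum_{0<j<d}|v_j|_{\omega(n)}^2+\norm{v_d}_\omega^2 .
\end{gather*}
Thus $|\cdot|:=|\cdot|_{-1}$ is the Euclidean norm, and $|\cdot|_m$ is distorted at step $m$ only. In the norm $\norm{\cdot}_\omega$, the middle slots of step $n$ carry the distortion of the parent of $n$.

On $E_n$ we have $|\cdot|_m=|\cdot|$ for $m\geq n$, and $\norm{\cdot}_\omega$ depends only on $\omega(0),\ldots,\omega(n-1)$. So each $E_n$ carries finitely many norms. The map $V:E_n\to E_{n+1}$ is an isometry for $\norm{\cdot}_\omega$ and for $|\cdot|_m$ with $m\neq n$. In all these cases its adjoint is $V^*v=(v_0+v_d)/\sqrt2$. We use the same symbols for operator norms, and write $\norm{A}_{\omega,\omega'}$ for the norm of $A$ from $\norm{\cdot}_\omega$ to $\norm{\cdot}_{\omega'}$. For an operator $A$ on $E_n$,
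\begin{equation}\label{ampliation}
|A\otimes1|_m=|A|_m,\qquad \norm{A\otimes1}_\omega=\max\big(\norm{A}_\omega,|A|_{\omega(n)}\big).
\end{equation}

Let $\II_n=t_n^2\C[t_n]$. For $v,w\in E_n$ put
\[
\Phi_n^\omega(v,w)=\max\big\{|\ip{Av}{w}_\omega|:A\in\II_n,\ |A|\leq1,\ \norm{A}_\omega\leq1\big\}.
\]
This function is continuous. If $n\geq1$, it is positive whenever $v_0\neq0$ and $w_d\neq0$, by Lemma \ref{coupling}(c). By compactness there is $\mu_n>0$ such that for every $\omega$,
\begin{equation}\label{mu}
\Phi_n^\omega(v,w)\geq\mu_n\quad\text{if }\ \norm{v}_\omega,\norm{w}_\omega\leq2\ \text{ and }\ \norm{v_0}_\omega,\norm{w_d}_\omega\geq\tfrac14 .
\end{equation}
Let $\mu_0=1$ and $\gamma_n=2^{-n-5}\min(\mu_0,\ldots,\mu_n)$. This number is known before step $n$ is performed, and it is the error allowed at that step. We shall have
\begin{equation}\label{Gamma}
\Gamma_n:=\sum_{k\geq n}\gamma_k\leq2^{-n-4}\min(1,\mu_n),\qquad\prod_k(1+\gamma_k)\leq2 .
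\end{equation}

There are two ways to pass from polynomials in $t_n$ to polynomials in $s=t_{n+1}$. For $A\in\C[t_n]$, let $p_A$ be the polynomial of degree less than $q_n$ with $A=p_A(t_n)$, and put
\[
\Lambda_n(A)=p_A(s).
\]
If $A\in\II_n$, then $g_A=p_A/z^2$ is a polynomial and $\Lambda_n(A)\in\II_{n+1}$. For $A,B\in\II_n$ put
\begin{equation}\label{split}
\Theta_n(A,B)=g_A(s)\frac{y^2-sy}{2}+g_B(s)\frac{y^2+sy}{2}.
\end{equation}
This also lies in $\II_{n+1}$, because $y=\varepsilon^{-1}s^{q_n}$.

\begin{lem}\label{parameters}
The parameters of step $n$ can be chosen so that the following hold for all $\omega,\omega'\in\Omega$.
\begin{enumerate}
\item[(a)] In each of the norms $|\cdot|_m$ and $\norm{\cdot}_\omega$, the operator $t_{n+1}-t_n\otimes1$ has norm at most $\gamma_n\exp(-(n+1)q_{n+1})$, and $\Lambda_n(A)-A\otimes1$ has norm at most $\gamma_n|A|$ for $A\in\C[t_n]$.
\item[(b)] In each of the norms $|\cdot|_m$ with $m\neq n$ and $\norm{\cdot}_{\omega,\omega'}$, the operator $\Theta_n(A,B)-(A\oplus0\oplus B)$ has norm at most $\gamma_n\max(|A|,|B|)$ for $A,B\in\II_n$.
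\item[(c)] For each $G\in\C[t_{n+1}]$ there is $A\in\C[t_n]$ with $\norm{G-A\otimes1}_\omega\leq\gamma_n|G|_n$.
\item[(d)] For each $G\in\C[t_{n+1}]$ and $m<n$ there is $A\in\C[t_n]$ with
\[
|A|_m\leq(1+\gamma_n)|G|_m,\qquad\norm{V^*GV-A}_\omega\leq\gamma_n|G|_m .
\]
\end{enumerate}
\end{lem}
\begin{proof}
We choose first $\tau$, then $R_n$, and then $\varepsilon$.

\emph{Choice of $\tau$.} Let $y_0=(-t_n)\oplus0\oplus t_n$, so that $|y-y_0|\leq\tau(1+|t_n|)$. Let $\Theta^0(A,B)$ be the expression \eqref{split} with $s$ replaced by $x$. If $y$ is also replaced by $y_0$, it becomes $A\oplus0\oplus B$. Hence for $\tau\leq1$,
\[
|\Theta^0(A,B)-(A\oplus0\oplus B)|\leq C\tau\max(|A|,|B|),
\]
where $C$ depends only on $t_n$. Every norm on $E_{n+1}$ that occurs in (b) is an $\ell^2$-sum of norms from the finite family on $E_n$. It is therefore equivalent to $|\cdot|$ with constants independent of $d$. So we can fix $\tau$, and with it $d$, $y$ and $r$, such that (b) holds for $\Theta^0$ with $\gamma_n/2$ in place of $\gamma_n$. All norms on $E_{n+1}$ except $|\cdot|_n$ are now determined.

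\emph{Choice of $R_n$.} Let $\mathcal A$ be the span of the operators $x^iy^j$ with $0\leq i<q_n$ and $0\leq j\leq d$. They are linearly independent by Lemma \ref{coupling}(a). Let $\mathcal A'$ be the span of those with $j\geq1$. The same lemma shows that
\[
\nu(Z)=\Big(\sum_{j=1}^d\big|(Z[e]_0)_j\big|^2\Big)^{1/2}
\]
is a norm on $\mathcal A'$. So $\norm{Z}_\omega\leq C'\nu(Z)$ on $\mathcal A'$, with $C'$ independent of $\omega$ and $R_n$. Each $G^0\in\mathcal A$ can be written as $A\otimes1+Z$ with $A\in\C[t_n]$ and $Z\in\mathcal A'$. The vector $(A\otimes1)[e]_0$ is supported in slot $0$, and $|[e]_0|_n=1$. Therefore
\[
R_n\nu(Z)\leq|G^0[e]_0|_n\leq|G^0|_n .
\]
Fix $R_n\geq\max(1,2C'/\gamma_n)$. Then (c) holds for all $G^0\in\mathcal A$ with $\gamma_n/2$ in place of $\gamma_n$. Moreover $G^0$ is a block matrix with entries in $\C[t_n]$. So $V^*G^0V\in\C[t_n]$, and $|V^*G^0V|_m\leq|G^0|_m$ for $m<n$. Thus (d) holds for $G^0$ with $0$ in place of $\gamma_n$.

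\emph{Choice of $\varepsilon$.} The operators $s^iy^j=\varepsilon^{-j}s^{i+q_nj}$ form a basis of $\C[s]$. So $x^iy^j\mapsto s^iy^j$ defines a linear bijection of $\mathcal A$ onto $\C[s]$. As $\varepsilon\to0$ it converges to the inclusion of $\mathcal A$ in the space of operators on $E_{n+1}$. Likewise $s\to x$, $\Lambda_n(A)\to A\otimes1$ and $\Theta_n\to\Theta^0$. All spaces involved are finite dimensional and only finitely many norms occur. Hence (a)--(d) hold for small $\varepsilon$.
\end{proof}

Let $\HH_\omega$ be the completion of $E_\infty=\bigcup_nE_n$ in the norm $\norm{\cdot}_\omega$, and let $P_n$ be the orthogonal projection onto $E_n$. Since $(A\otimes1)V=VA$, the operators $t_n$, $t_n\otimes1$, $t_n\otimes1\otimes1,\ldots$ define an operator $\hat t_n$ on $E_\infty$. By \eqref{ampliation} and Lemma \ref{parameters}(a), the $\hat t_n$ are bounded on $\HH_\omega$ and converge in norm to an operator $T_\omega$, with
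\begin{equation}\label{limit}
\norm{\hat t_n}_\omega,\ \norm{T_\omega}_\omega\leq\tfrac1{16},\qquad\norm{T_\omega-\hat t_n}_\omega\leq\exp(-(n+1)q_{n+1}).
\end{equation}
In particular $t_nP_n\to T_\omega$ strongly. From now on $\HH$ denotes the completion of $E_\infty$ in the Euclidean norm.

\begin{prop}\label{continuous}
Each $T_\omega$ is quasinilpotent. There are unitaries $D_\omega:\HH_\omega\to\HH$ that fix $e$ and preserve each $E_n$, such that $\omega\mapsto\widetilde T_\omega:=D_\omega T_\omega D_\omega^{-1}$ is strongly continuous.
\end{prop}
\begin{proof}
Since $\hat t_n^{\,q_n}=0$, we get $\norm{T_\omega^{q_n}}_\omega\leq q_n\exp(-(n+1)q_{n+1})$ from \eqref{limit}. So the spectral radius is zero. The standard basis of $E_n$ is orthogonal in all our norms. Hence there is a unique positive diagonal matrix $D_{\omega,n}$ with $|D_{\omega,n}v|=\norm{v}_\omega$ on $E_n$. The matrix $D_{\omega,n+1}$ acts as $D_{\omega,n}$ in slots $0$ and $d$, so these matrices fit together into a unitary $D_\omega$. For $v\in E_n$, the vector $\widetilde T_\omega v$ is within $\exp(-n)|v|$ of $D_{\omega,n}t_nD_{\omega,n}^{-1}v$, which depends on only $n$ coordinates of $\omega$. As $n$ can be taken arbitrarily large, $\omega\mapsto\widetilde T_\omega v$ is continuous for $v\in E_\infty$, and hence for all $v\in\HH$.
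\end{proof}

\section{Quasisimilarity of the $T_\omega$}
In this section we construct a transitive family in the commutant of $T_\omega$. Its members also map $\HH_\omega$ boundedly into every $\HH_{\omega'}$. We work in slightly greater generality, which is needed in Section 5.

Fix $\omega\in\Omega$. Let $b\in\N$, $A\in\II_b$ and $Z\subset\N$. Define $A_n\in\II_n$ for $n\geq b$ by $A_b=A$ and
\begin{equation}\label{sequence}
A_{n+1}=\begin{cases}\Theta_n(A_n,A_n)&\text{if }n\in Z,\\ \Lambda_n(A_n)&\text{if }n\notin Z.\end{cases}
\end{equation}
So the middle slots are switched off at the steps in $Z$. Define the \emph{boundary} of $Z$ by
\[
\partial Z=\{m\in Z:\ m\text{ has a child outside }Z\}.
\]

\begin{lem}\label{bounded}
For $v\in E_\infty$ the limit $A^Zv=\lim_nA_nv$ exists in $\HH_\omega$, and
\begin{equation}\label{approx}
\norm{A^Zv-A_nv}_\omega\leq2\Gamma_n|A|\,\norm{v}_\omega\qquad(n\geq b,\ v\in E_n).
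\end{equation}
For each finite set $F\subset\N$ there is a constant $C(A,F)$ such that $\norm{A_n}_\omega\leq C(A,F)$ for all $n$ and all $Z$ with $\partial Z\subset F$. For such $Z$ the map $A^Z$ extends to a bounded operator on $\HH_\omega$, which is the strong limit of $A_nP_n$.
\end{lem}
\begin{proof}
Parts (a) and (b) of Lemma \ref{parameters} give $|A_{n+1}|\leq(1+\gamma_n)|A_n|$, so $|A_n|\leq2|A|$. Both $A_n\otimes1$ and $A_n\oplus0\oplus A_n$ agree with $A_n$ on $E_n$. Hence $\norm{A_{n+1}v-A_nv}_\omega\leq2\gamma_n|A|\norm{v}_\omega$ for $v\in E_n$. This proves the convergence and \eqref{approx}.

Let $M$ be the largest of the norms $|A|_m$ and $\norm{A}_\omega$. The same two estimates give
\[
|A_{n+1}|_m\leq|A_n|_m+2\gamma_n|A|\qquad\text{unless }n=m\in Z.
\]
In the exceptional case $|A_{m+1}|_m\leq c_m|A|$, where $c_m$ depends only on the linear map $\Theta_m$. Therefore
\[
\sup_n|A_n|_m\leq M':=M+|A|+\sum_{k\in F}c_k|A|\qquad\text{if }m\notin Z\text{ or }m\in F.
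\]
If $n\in Z$, then $\norm{A_{n+1}}_\omega\leq\norm{A_n}_\omega+2\gamma_n|A|$. If $n\notin Z$, then its parent $\omega(n)$ is either outside $Z$ or in $\partial Z\subset F$. In that case \eqref{ampliation} gives
\[
\norm{A_{n+1}}_\omega\leq\max(\norm{A_n}_\omega,M')+2\gamma_n|A| .
\]
So $\norm{A_n}_\omega\leq M'+|A|$ for all $n$.
\end{proof}

The set $Z=\N$ has empty boundary. We may therefore consider the family of bounded operators
\[
\GG_\omega=\{A^\N:\ b\in\N,\ A\in\II_b\}\subset\mathcal B(\HH_\omega).
\]

\begin{prop}\label{transitive family}
For all non-zero $\xi,\eta\in\HH_\omega$ there is $G\in\GG_\omega$ with $\ip{G\xi}{\eta}_\omega\neq0$.
\end{prop}
\begin{proof}
We drop $\omega$ from the notation. Let $v,w\in E_{n+1}$. Choose $A,B$ as in the definition of $\Phi_n$ with $\ip{Av_0}{w_0}=\Phi_n(v_0,w_0)$ and $\ip{Bv_d}{w_d}=\Phi_n(v_d,w_d)$. By Lemma \ref{parameters}(b), both norms of $\Theta_n(A,B)$ are at most $1+\gamma_n$, and
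\[
(1+\gamma_n)\Phi_{n+1}(v,w)\geq\Phi_n(v_0,w_0)+\Phi_n(v_d,w_d)-\gamma_n\norm{v}\norm{w}.
\]
Since $\Phi_{n+1}(v,w)\leq\norm{v}\norm{w}$, it follows that
\begin{equation}\label{average}
\Phi_{n+1}(v,w)\geq\frac12\sum_{j\in\{0,d\}}\Phi_n(\sqrt2v_j,\sqrt2w_j)-\gamma_n(\norm{v}^2+\norm{w}^2).
\end{equation}

We may assume that $\xi$ and $\eta$ are unit vectors. Choose $b\geq1$ and unit vectors $\alpha,\beta\in E_{b-1}$ with $\norm{\xi-\alpha},\norm{\eta-\beta}\leq1/8$. We claim that for $n\geq b$ and $v,w\in E_n$,
\[
\Phi_n(v,w)\geq\mu_b\big(1-16\norm{v-\alpha}^2-16\norm{w-\beta}^2\big)-(\Gamma_b-\Gamma_n)(\norm{v}^2+\norm{w}^2).
\]
For $n=b$ the right side is positive only if $\norm{v-\alpha},\norm{w-\beta}<1/4$, and then \eqref{mu} applies. The inductive step follows from \eqref{average}, because
\[
\frac12\sum_{j\in\{0,d\}}\norm{\sqrt2v_j-c}^2\leq\norm{v-c}^2\qquad(v\in E_{n+1},\ c\in E_n).
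\]

The claim and \eqref{Gamma} give $\Phi_n(P_n\xi,P_n\eta)\geq\mu_b/2-2\Gamma_b\geq\mu_b/4$ for all $n\geq b$. Let $A\in\II_n$ attain this maximum and put $G=A^\N$. Then $\norm{G}\leq1+2\Gamma_n\leq2$ by Lemma \ref{parameters}(b). By \eqref{approx},
\[
|\ip{G\xi}{\eta}|\geq\frac{\mu_b}{4}-2\Gamma_n-2\norm{\xi-P_n\xi}-2\norm{\eta-P_n\eta},
\]
which is positive for large $n$.
\end{proof}

\begin{thm}\label{quasisimilar}
The operators $T_\omega$ and $T_{\omega'}$ are quasisimilar for all $\omega,\omega'\in\Omega$.
\end{thm}
\begin{proof}
By Proposition \ref{transitive family} there are $b$ and $A\in\II_b$ with $A^\N e\neq0$ in $\HH_{\omega'}$. Let $(A_n)$ be the sequence \eqref{sequence} with $Z=\N$. Lemma \ref{parameters}(b) gives
\[
\norm{A_{n+1}}_{\omega,\omega'}\leq\norm{A_n}_{\omega,\omega'}+2\gamma_n|A| .
\]
So the operators $A_nP_n:\HH_\omega\to\HH_{\omega'}$ are uniformly bounded. They converge on $E_\infty$, and hence strongly, to an operator $X$ with $Xe\neq0$.

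All polynomials in $t_n$ commute, and products of strongly convergent sequences converge strongly. It follows that $XT_\omega=T_{\omega'}X$, and that $XB^\N=B^\N X$ for every $k$ and $B\in\II_k$. Therefore $\ker X$ is invariant under $\GG_\omega$ and the closure of $\ran X$ is invariant under $\GG_{\omega'}$. Both families are transitive and $X\neq0$. So $X$ is injective and has dense range. Now exchange $\omega$ and $\omega'$.
\end{proof}

\begin{cor}\label{cyclic}
The vector $e$ is cyclic for every $T_\omega$.
\end{cor}
\begin{proof}
If $Z$ is finite, then from some step on \eqref{sequence} reads $A_n=p(t_n)$ for one fixed polynomial $p$. So $A^Z=p(T_\omega)$. By \eqref{approx}, $A^\N e$ is the limit of $A^{\{0,\ldots,k\}}e$ as $k\to\infty$. Hence the cyclic subspace generated by $e$ contains $\GG_\omega e$, whose orthogonal complement is zero by Proposition \ref{transitive family}.
\end{proof}

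\section{Invariant subspaces of $T_\omega$}
The main result is the following.

\begin{thm}\label{main}
The operator $T_\omega$ is transitive if and only if $\omega\in\WF$.
\end{thm}

We prove the two implications separately. The polynomials in the proof of Corollary \ref{cyclic} converge to $A^\N$ on $E_\infty$, but their norms need not be bounded. When there is no branch, we can instead reach $A^\N$ by iterated bounded limits, switching off the descendants of each node before the node itself.

\begin{prop}\label{no branch}
If $\omega\in\WF$, then $\GG_\omega\subset\WW(T_\omega)$. Hence $T_\omega$ is transitive.
\end{prop}
\begin{proof}
Call $Z\subset\N$ \emph{good} if $\partial Z$ is finite and $A^Z\in\WW(T_\omega)$ for all $b$ and all $A\in\II_b$. We must show that $\N$ is good. We use three facts.

(i) The empty set is good, since $A^\emptyset=p_A(T_\omega)$.

(ii) Suppose that $Z$ is good, $\partial Z'$ is finite, and $Z'$ differs from $Z$ by a finite set. Then $Z'$ is good. Indeed, let $(A_n)$ be the sequence \eqref{sequence} for $Z'$. Then $A^{Z'}=(A_n)^Z$ for large $n$.

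(iii) Suppose that $Z_0\subset Z_1\subset\cdots$ are good and that all $\partial Z_k$ lie in one finite set $F$. Then $Z=\bigcup_kZ_k$ is good. Indeed, $\partial Z\subset F$. Since $A_n$ depends only on $Z\cap[0,n)$, estimate \eqref{approx} shows that $A^{Z_k}v\to A^Zv$ for $v\in E_\infty$. The operators $A^{Z_k}$ are uniformly bounded by Lemma \ref{bounded}, so $A^{Z_k}\to A^Z$ strongly.

For $m\geq-1$ let $\Delta(m)$ be the set of descendants of $m$, not including $m$. Call $m$ \emph{regular} if $Z\cup\Delta(m)$ is good whenever $Z$ is good. We claim that $m$ is regular if all its children are.

Let $c_1,c_2,\ldots$ be the children of $m$; the list may be finite or empty. Let $Z_0$ be good and put
\[
Z_k=Z_{k-1}\cup\Delta(c_k)\cup\{c_k\}.
\]
The set added here contains all the children of its elements, so $\partial Z_k\subset\partial Z_0$. If $Z_{k-1}$ is good, then so is $Z_{k-1}\cup\Delta(c_k)$ because $c_k$ is regular, and so is $Z_k$ by (ii). By (iii), the union $Z_0\cup\Delta(m)$ of the $Z_k$ is good. This proves the claim.

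If the root $-1$ were not regular, it would have a child that is not regular, and that child would have another. Continuing in this way would produce a branch. So the root is regular, and $\N=\emptyset\cup\Delta(-1)$ is good by (i). The last assertion follows from Proposition \ref{transitive family}.
\end{proof}

We turn to the converse. For $v,w\in E_n$ and $m\geq-1$ let
\[
\rho_{n,m}(v,w)=\max\big\{|\ip{Av}{w}_\omega|:\ A\in\C[t_n],\ |A|_m\leq1\big\}.
\]
Say that two vectors $v,w\in E_{n+1}$ \emph{cancel at step $n$} if
\[
\ip{(A\otimes1)v}{w}_\omega=0\qquad\text{for all }A\in\C[t_n].
\]
The first lemma says that any pair can be made to cancel by using the middle slots. The second says that it can then be made to cancel again, at little cost, at any child of $n$.

\begin{lem}\label{correct}
Let $v,w\in E_n$. There are $h,h'\in E_{n+1}$, orthogonal to $E_n$, such that $v+h$ and $w+h'$ cancel at step $n$ and
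\[
\norm{h}_\omega^2=\norm{h'}_\omega^2=\rho_{n,\omega(n)}(v,w).
\]
\end{lem}
\begin{proof}
Put $m=\omega(n)$ and $\rho=\rho_{n,m}(v,w)$. By the Hahn--Banach theorem, $A\mapsto-\ip{Av}{w}_\omega$ extends from $\C[t_n]$ to a functional of norm $\rho$ on all operators on the Hilbert space $(E_n,|\cdot|_m)$. This functional is represented by a matrix of trace norm $\rho$. Its singular value decomposition gives $h_i,h_i'\in E_n$ with
\[
-\ip{Av}{w}_\omega=\sum_{i=1}^{q_n}\ip{Ah_i}{h_i'}_m\quad(A\in\C[t_n]),\qquad\sum_i|h_i|_m^2=\sum_i|h_i'|_m^2=\rho.
\]
Since $q_n<d$, the slots $1,\ldots,q_n$ are middle slots, and $\norm{\cdot}_\omega$ equals $|\cdot|_m$ on each of them. The vectors $v,w$ are supported in slots $0$ and $d$. So $h=\sum_i[h_i]_i$ and $h'=\sum_i[h_i']_i$ are as required.
\end{proof}

\begin{lem}\label{cheap}
If $v,w\in E_{m+1}$ cancel at step $m$, then
\[
\rho_{n,m}(v,w)\leq2\Gamma_m\norm{v}_\omega\norm{w}_\omega\qquad\text{for all }n>m.
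\]
\end{lem}
\begin{proof}
Lemma \ref{parameters}(c) gives $\rho_{m+1,m}(v,w)\leq\gamma_m\norm{v}_\omega\norm{w}_\omega$. For $n>m$, Lemma \ref{parameters}(d) gives
\[
\rho_{n+1,m}(v,w)\leq(1+\gamma_n)\rho_{n,m}(v,w)+\gamma_n\norm{v}_\omega\norm{w}_\omega .
\]
Iterate this inequality and use \eqref{Gamma}.
\end{proof}

\begin{prop}\label{branch}
If $\omega$ has a branch, then $T_\omega$ has a nontrivial invariant subspace.
\end{prop}
\begin{proof}
Let $n_0<n_1<\cdots$ be a branch. Apply Lemma \ref{correct} at step $n_0$ to the pair $e,e$ and call the resulting pair $\xi_0,\eta_0$. Given $\xi_k,\eta_k\in E_{n_k+1}\subset E_{n_{k+1}}$, apply it at step $n_{k+1}$ to obtain $\xi_{k+1},\eta_{k+1}$. Then $\xi_k$ and $\eta_k$ cancel at step $n_k$ and have equal norms. Since $\omega(n_{k+1})=n_k$, Lemma \ref{cheap} gives
\[
\norm{\xi_{k+1}}_\omega^2\leq(1+2\Gamma_{n_k})\norm{\xi_k}_\omega^2 .
\]
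By \eqref{Gamma} both sequences are bounded. Each has pairwise orthogonal increments, so they converge to vectors $\xi,\eta\in\HH_\omega$. These are non-zero because $\ip{\xi}{e}_\omega=\ip{\eta}{e}_\omega=1$. For every $j\geq0$, by \eqref{limit},
\[
\ip{T_\omega^j\xi}{\eta}_\omega=\lim_{k\to\infty}\ip{(t_{n_k}^j\otimes1)\xi_k}{\eta_k}_\omega=0 .
\]
So the cyclic subspace generated by $\xi$ is nontrivial.
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{A}]
Take $T=\widetilde T_\omega$ with $\omega(n)=-1$ for all $n$, and $S=\widetilde T_{\omega'}$ with $\omega'(n)=n-1$ for all $n$. Then $\omega$ has no branch, while $0,1,2,\ldots$ is a branch of $\omega'$. Apply Proposition \ref{continuous} and Theorems \ref{quasisimilar} and \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The triples $(T,\xi,\eta)$ with $\norm{\xi}=\norm{\eta}=1$ and $\ip{T^j\xi}{\eta}=0$ for all $j\geq0$ form a closed set. Its projection is the set of contractions that are not transitive. So the transitive contractions form a coanalytic set. Its preimage under the continuous map $\omega\mapsto\widetilde T_\omega$ is $\WF$, which is complete by Proposition \ref{WF}.
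\end{proof}

It follows that invariant subspaces cannot be found by a Borel rule even when they exist.

\begin{cor}
There is no Borel map $\sigma$ from the unit ball of $\mathcal B(\HH)$ to $\HH$ such that $\sigma(T)$ is a non-zero non-cyclic vector for $T$ whenever $T$ has one.
\end{cor}
\begin{proof}
The pairs $(T,\xi)$ with $\xi$ cyclic for $T$ form a $G_\delta$ set. If $\sigma$ existed, the transitive contractions would be those for which $\sigma(T)$ is zero or cyclic. They would then form a Borel set.
\end{proof}

\section{Minimal invariant subspaces of universal operators}
We now transfer the family $T_\omega$ to an arbitrary universal operator, and then in a more explicit way to $C_{\phi_a}$. In this section $T_\omega$ and $\hat t_n$ are regarded as operators on $\HH$ by means of Proposition \ref{continuous}.

For any operator $U$ on a separable Hilbert space, the set
\[
\mathcal M(U)=\{f:K_f\text{ is minimal}\}
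\]
is coanalytic. Indeed, the relation $g\in K_f$ is $G_\delta$, and a non-zero $f$ lies outside $\mathcal M(U)$ exactly when there is $g\neq0$ with $g\in K_f$ and $f\notin K_g$.

\begin{proof}[Proof of Theorem \ref{C}]
Let $B$ be the backward shift on $\ell^2(\N,\HH)$. By universality there are $c\neq0$ and an operator $J$, bounded and bounded below, with $(U-\lambda I)J=cJB$. Following Rota \cite{Rota}, put
\[
Y_\omega v=(v,T_\omega v,T_\omega^2v,\ldots).
\]
This operator is bounded and bounded below, and $BY_\omega=Y_\omega T_\omega$. The vector $f_\omega=JY_\omega e$ depends continuously on $\omega$, since $\norm{T_\omega}\leq1/16$. By Corollary \ref{cyclic} we have $K_{f_\omega}=JY_\omega\HH$, and the restriction of $U$ to this space is similar to $\lambda I+cT_\omega$. By Theorem \ref{main}, $f_\omega\in\mathcal M(U)$ if and only if $\omega\in\WF$.
\end{proof}

By \cite{NRW} and \cite{CN}, Theorem \ref{C} applies to $C_\phi$ on $H^2$ for every linear fractional self-map $\phi$ of $\D$ with two distinct fixed points outside $\D$.

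\begin{proof}[Proof of Theorem \ref{D}]
Put $\ell=\log(1/a)$ and $Q=\min(1,1/\ell)\,T_\omega$. Then $\norm{Q}$ and $\ell\norm{Q}$ are at most $1/16$. Choose an orthonormal basis $e_1=e,e_2,\ldots$ of $\HH$ whose first $q_n$ vectors span $E_n$ for every $n$. Let $J$ be the isometry of $\HH$ into the $\ell$-periodic functions on $\R$, with the norm of $L^2([0,\ell],dx/\ell)$, given by $Je_k=\exp(2\pi ikx/\ell)$. For $v\in\HH$ define
\[
G_v(x)=\sum_{j\geq0}\frac{x^j}{j!}(JQ^jv)(x),\qquad g_v(u)=u^{m+1}G_v(\log u).
\]
For $n\in\mathbb Z$ the series converges in $L^2([n\ell,(n+1)\ell],dx/\ell)$, where its norm is at most $\exp((|n|+1)\ell/16)\norm{v}$. For $n=0$ its norm is at least $(2-\exp(1/16))\norm{v}$. Since
\[
\int_0^\infty|g_v(u)|^2e^{-u}\,du=\int_\R|G_v(x)|^2\exp\big((2m+3)x-\exp x\big)\,dx,
\]
the map $X_\omega v=\mathcal Lg_v$ from $\HH$ to $H^2$ is bounded and bounded below.

Periodicity gives $G_v(x-\ell)=G_{\exp(-\ell Q)v}(x)$, and so
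\[
C_{\phi_a}X_\omega=a^{m+1}X_\omega\exp(-\ell Q).
\]
The operators $Q$ and $\exp(-\ell Q)$ are norm limits of polynomials in each other, so they have the same invariant subspaces. Put $f_\omega=X_\omega e$. By Corollary \ref{cyclic}, $K_{f_\omega}=X_\omega\HH$. This space is minimal if and only if $\omega\in\WF$. Each $Q^je$ depends continuously on $\omega$, and the bounds above are uniform in $\omega$. By dominated convergence $\omega\mapsto f_\omega$ is continuous. So $\mathcal F=\{f_\omega:\omega\in\Omega\}$ is compact and satisfies (3). It satisfies (2) by Theorem \ref{quasisimilar}.

It remains to prove (1). Let $q_n<k\leq q_{n+1}$. Then $e_k$ is orthogonal to $\hat t_n^{\,j}e\in E_n$, so \eqref{limit} gives
\[
|\ip{Q^je}{e_k}|\leq\norm{T_\omega^j-\hat t_n^{\,j}}\leq j\,16^{1-j}\exp(-(n+1)q_{n+1})\leq\exp(-(n+1)k).
\]
Thus the Fourier coefficients of $JQ^je$ decay faster than any exponential, uniformly in $j$ and $\omega$. Each $JQ^je$ is therefore entire, and these functions are uniformly bounded on the strip $|\operatorname{Im}x|\leq\pi$. Hence $G_e$ is holomorphic in that strip and $|G_e(x)|\leq C_1\exp|x|$ there. It follows that $g_e$ is holomorphic on $\C\setminus(-\infty,0]$, with
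\[
|g_e(u)|\leq C_2\big(|u|^m+|u|^{m+2}\big).
\]
The integral \eqref{Laguerre} now continues $f_\omega$ holomorphically to $\C\setminus[1,\infty)$. It also gives $|f_\omega(z)|\leq C|1-z|^m$ on $\D$, with $C$ independent of $\omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Brown} S. W. Brown, \emph{Some invariant subspaces for subnormal operators}, Integral Equations Operator Theory \textbf{1} (1978), 310--333.

\bibitem{CEN1} J. R. Carmo, B. H. Eidt and S. W. Noor, \emph{Minimal invariant subspaces for an affine composition operator}, arXiv:2306.09439.

\bibitem{CEN2} J. R. Carmo, B. H. Eidt and S. W. Noor, \emph{Universal operators: topology and consequences of ISP failure}, arXiv:2610.22694.

\bibitem{CN} J. R. Carmo and S. W. Noor, \emph{Universal composition operators}, J. Operator Theory \textbf{87} (2022), 137--156.

\bibitem{CCFH} B. Chen, G. Cheng, X. Fang and S. Hou, \emph{A construction of Bergman invariant subspaces with infinite-dimensional gaps}, arXiv:2612.05976.

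\bibitem{Claude} Claude (Anthropic), preprint giving a negative solution of the invariant subspace problem for Hilbert space, December 2, 2026.

\bibitem{GG} E. A. Gallardo-Guti\'errez and P. Gorkin, \emph{Minimal invariant subspaces for composition operators}, J. Math. Pures Appl. \textbf{95} (2011), 245--259.

\bibitem{Herrero} D. A. Herrero, \emph{Quasisimilarity does not preserve the hyperlattice}, Proc. Amer. Math. Soc. \textbf{65} (1977), 80--84.

\bibitem{Hoover} T. B. Hoover, \emph{Quasi-similarity of operators}, Illinois J. Math. \textbf{16} (1972), 678--686.

\bibitem{Kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, New York, 1995.

\bibitem{KL} A. S. Kechris and A. Louveau, \emph{Descriptive Set Theory and the Structure of Sets of Uniqueness}, Cambridge University Press, 1987.

\bibitem{Kubrusly} C. S. Kubrusly, \emph{An Introduction to Models and Decompositions in Operator Theory}, Birkh\"auser, Boston, 1997.

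\bibitem{Matache} V. Matache, \emph{On the minimal invariant subspaces of the hyperbolic composition operator}, Proc. Amer. Math. Soc. \textbf{119} (1993), 837--841.

\bibitem{MG} D. Mathur and D. Gupta, \emph{Quasinilpotent counterexamples to the invariant subspace problem on reflexive $L^p$ spaces}, arXiv:2612.12033.

\bibitem{NRW} E. Nordgren, P. Rosenthal and F. S. Wintrobe, \emph{Invertible composition operators on $H^p$}, J. Funct. Anal. \textbf{73} (1987), 324--344.

\bibitem{OpenAI} OpenAI, \emph{Backward intertwiners and a transitive commutant}, preprint, September 2026, github.com/openai/math.

\bibitem{RR} H. Radjavi and P. Rosenthal, \emph{Invariant Subspaces}, Springer, New York, 1973.

\bibitem{Rota} G.-C. Rota, \emph{On models for linear operators}, Comm. Pure Appl. Math. \textbf{13} (1960), 469--472.

\bibitem{Sarason} D. Sarason, \emph{Weak-star generators of $H^\infty$}, Pacific J. Math. \textbf{17} (1966), 519--528.

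\bibitem{SNF} B. Sz.-Nagy and C. Foia\c{s}, \emph{Harmonic Analysis of Operators on Hilbert Space}, North-Holland, Amsterdam, 1970.

\end{thebibliography}
\end{document}
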